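\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}

\newtheorem{Theorem}[subsubsection]{Theorem}
\newtheorem{Proposition-Definition}[subsubsection]{Proposition-Definition}
\newtheorem{Lemma}[subsubsection]{Lemma}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Corollary}[subsubsection]{Corollary}
\newtheorem{Conjecture}[subsubsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{Example}[subsubsection]{Example}
\newtheorem{Remark}[subsubsection]{Remark}
\newtheorem{Definition}[subsubsection]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fF}{\mathfrak F}
\newcommand{\oT}{\overline{\mathfrak T}}
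\newcommand{\oF}{\overline{\mathfrak F}}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\modd}{mod}

\begin{document}

\title{The completion of a $\mathcal G$-system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $g$-vectors of the support $\tau$-tilting pairs over a finite dimensional algebra form a $\mathcal G$-system. Its cones cover $\RR^n$ only in the $\tau$-tilting finite case. We prove that they are always part of a canonical complete simplicial fan, whose rational cones are all unimodular. The closure of every TF equivalence class is a cone of this fan. It follows that every vector of $\ZZ^n$ is, in exactly one way, a sum of pairwise compatible ``primes'', and that pairwise compatible primes are part of a $\ZZ$-basis. Co-Bongartz completions extend to all cones.

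Asai and Iyama conjectured that the TF equivalence class of an integer vector is determined by the canonical decompositions of its multiples. We prove this when at most one prime summand is wild, and we disprove it in general. For an arbitrary skew-symmetric cluster algebra with a non-degenerate potential, we obtain a mutation invariant complete simplicial fan which contains the $g$-vector fan.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The $g$-vectors of Fomin and Zelevinsky \cite{FZ} place the cluster variables of a cluster algebra of rank $n$ in the lattice $\ZZ^n$. Each cluster gives a $\ZZ$-basis, and a cluster monomial is recovered from its $g$-vector. The same picture appears in $\tau$-tilting theory \cite{AIR}, where $n$ is the number of simple modules over a finite dimensional algebra $A$. Cao \cite{C} isolated the combinatorics behind it in the notion of a {\em $\mathcal G$-system}. This is a family of $\ZZ$-bases of $\ZZ^n$ on which mutations and co-Bongartz completions act, and in which a vector has at most one expression as a positive combination of elements of one basis. Co-Bongartz completions generalize the $g$-pairs of \cite{CL}.

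A $\mathcal G$-system usually sees only a part of $\RR^n$. The cones spanned by the bases cover $\RR^n$ only if $A$ is $\tau$-tilting finite \cite{DIJ,A1}, and for a wild algebra they may miss an open set. Two constructions have been used to describe the remaining vectors. The first is the {\em canonical decomposition} of Derksen and Fei \cite{DF}, which decomposes a general projective presentation. The second is the partition of $\RR^n$ into {\em TF equivalence classes}, introduced by Asai \cite{A1} on the basis of \cite{K,BKT,BST}. Two weights are TF equivalent when they define the same semistable torsion pairs. Broomhead, Pauksztello, Ploog and Woolf \cite{BPPW} organized the cones attached to torsion pairs into the {\em heart fan}.

Asai and Iyama \cite[Conjecture 1.2]{AI} conjectured that the two constructions agree: the TF equivalence class of $\theta\in\ZZ^n$ should be the open cone spanned by the canonical summands of the multiples of $\theta$. They proved this for $E$-tame algebras and for hereditary algebras; for the latter see also the work of Derksen and Weyman \cite{DW}. Recent work \cite{A2,MP} produces infinite families of bricks from an integer vector outside the $g$-vector fan. As far as we know, for a general algebra it was not known whether the closure of a TF equivalence class is even polyhedral.

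The purpose of this paper is to determine the shape of these cones for all algebras. We prove that the heart fan of $A$ is a complete {\em simplicial} fan, and that the closure of each TF equivalence class is one of its cones (Theorem \ref{thmfan} and Proposition \ref{proclosure}). If $\theta\in\ZZ^n$, then its class is the open cone spanned by a {\em part of a $\ZZ$-basis}, and the dimension vectors of the $\theta$-stable modules generate the whole lattice orthogonal to this cone (Theorem \ref{thmlattice}). We call the primitive integer vectors on the rays of the fan {\em primes}. Every vector of $\ZZ^n$ is then a sum of pairwise compatible primes in exactly one way (Theorem \ref{thmprime}), much as a multicurve on a surface is the sum of its components. The $n$-dimensional cones form the $\mathcal G$-system of $A$, and its co-Bongartz completions extend to all cones (Proposition-Definition \ref{prodefcompletion}).

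The decomposition into primes is in general finer than the canonical decomposition, and the conjecture of Asai and Iyama is false. For each $m\geq 2$ we give an algebra with $2m$ simple modules and a vector $\theta$ whose TF equivalence class has dimension $m$, although all multiples of $\theta$ are indecomposable (Theorem \ref{thmcounter}). On the other hand, the conjectured formula holds over any algebra if at most one prime summand of $\theta$ is wild (Theorem \ref{thmonewild}).

The method is to read a weight as an additive function on a tilted heart. Nonnegative additive functions on an abelian category have infima, and those with integer values are sums of multiplicity functions of a Serre quotient. Both principles are old. The first is the Riesz decomposition property that comes from refining filtrations (compare \cite{Br}), combined with Yudin's theorem that a finite dimensional closed lattice cone is simplicial. The second is in the spirit of Crawley-Boevey's work on additive functions \cite{CB}. We prove both in the form we need. What is new is their application to the wall and chamber structure.

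The sections are arranged as follows. Section 2 fixes notation and states the results that we quote. Section 3 treats additive functions. In Section 4 we prove the main theorems, for any length category with finitely many simple objects. In Section 5 we extend co-Bongartz completions to all cones. In Section 6 we compare primes with canonical summands. In Section 7 we apply the results to skew-symmetric cluster algebras, whose Jacobian algebras need not be finite dimensional.

We close this introduction with what is not proved here. We do not decide when all $n$-dimensional cones are connected by mutations. We also do not settle Demonet's conjecture (see \cite{A2}). In our language it says that $A$ is $\tau$-tilting finite as soon as every prime is the $g$-vector of a $\tau$-rigid pair.

\section{Preliminaries}

\subsection{Fans and $\mathcal G$-systems}

Let $\be_1,\dots,\be_n$ be the standard basis of $\ZZ^n$. For $X\subseteq\RR^n$, let $\cone(X)$ be the set of nonnegative linear combinations of elements of $X$, let $\cone^\circ(X)$ be its relative interior, and let $\RR X$ be the span of $X$. A cone is {\bf simplicial} if it is spanned by linearly independent vectors. It is {\bf unimodular} if it is spanned by a part of a $\ZZ$-basis of $\ZZ^n$.

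A {\bf fan} is a set of polyhedral cones which is closed under taking faces, and in which the intersection of two members is a face of both. It is {\bf complete} if its members cover $\RR^n$. We do not require a fan to be locally finite or countable.

\begin{Definition}\cite{C}\label{defgsystem}
A {\bf $\mathcal G$-system} is a set $\mathcal G$ of $\ZZ$-bases of $\ZZ^n$ which contains $\{\be_1,\dots,\be_n\}$ and has the following properties.

(a) For $G\in\mathcal G$ and ${\bf g}\in G$, some $G'\in\mathcal G$ satisfies $G\cap G'=G\setminus\{{\bf g}\}$.

(b) For $G\in\mathcal G$ and $J\subseteq\{\be_1,\dots,\be_n\}$, some $G'\in\mathcal G$ satisfies $J\subseteq G'$ and $G\subseteq\cone(G')+\RR J$.

(c) A vector has at most one expression as a positive combination of a subset of a member of $\mathcal G$.
\end{Definition}

The basis $G'$ in (b) is unique \cite{C}. It is the {\bf co-Bongartz completion} $\mathcal T_J(G)$.

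\subsection{Weights and torsion pairs}

Let $\cA$ be an essentially small abelian category in which all objects have finite length, and which has finitely many simple objects $S_1,\dots,S_n$. We call such an $\cA$ a {\bf length category of rank $n$}. A {\bf weight} is a homomorphism $\theta:K_0(\cA)\to\RR$. We identify it with $(\theta(S_1),\dots,\theta(S_n))\in\RR^n$, and we call it {\bf integral} if this vector lies in $\ZZ^n$. Thus $\be_k(M)$ is the multiplicity of $S_k$ in $M$.

A full subcategory $\fT$ of $\cA$ which is closed under quotients and extensions is a {\bf torsion class}. It gives a torsion pair $(\fT,\fF)$ with $\fF=\fT^\bot$. We write $tM$ for the torsion subobject of $M$. For a weight $\theta$, put
\begin{align*}
\oT_\theta&=\{M\mid \theta(N)\geq0\text{ for all quotients $N$ of }M\},\\
\fT_\theta&=\{M\mid \theta(N)>0\text{ for all nonzero quotients $N$ of }M\},\\
\oF_\theta&=\{M\mid \theta(L)\leq0\text{ for all subobjects $L$ of }M\},\\
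\fF_\theta&=\{M\mid \theta(L)<0\text{ for all nonzero subobjects $L$ of }M\}.
\end{align*}

\begin{Proposition}\cite{BKT}
Both $(\oT_\theta,\fF_\theta)$ and $(\fT_\theta,\oF_\theta)$ are torsion pairs in $\cA$.
\end{Proposition}

The objects of $\cW_\theta=\oT_\theta\cap\oF_\theta$ are {\bf $\theta$-semistable}. They form a length category, whose simple objects are called {\bf $\theta$-stable} \cite{K}. Two weights $\theta,\eta$ are {\bf TF equivalent} \cite{A1} if $\oT_\theta=\oT_\eta$ and $\oF_\theta=\oF_\eta$. We denote the class of $\theta$ by $[\theta]$.

\subsection{Tilted hearts}

Let $\mathcal D$ be a triangulated category with a bounded $t$-structure whose heart is $\cA$, for example $\mathcal D=D^b(\cA)$. For a torsion pair $(\fT,\fF)$, put
$$\cH(\fT)=\{X\in\mathcal D\mid H^{-1}(X)\in\fF,\ H^0(X)\in\fT,\ H^i(X)=0\text{ for }i\neq-1,0\}.$$
For hearts of bounded $t$-structures we write $\cH\leq\cH'$ if the aisle of $\cH$ contains the aisle of $\cH'$. Thus $\cA\leq\cA[1]$.

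\begin{Theorem}\cite{HRS,W}\label{thmhrs}
The map $\fT\mapsto\cH(\fT)$ is an order reversing bijection from the torsion classes of $\cA$ to the hearts $\cH$ of bounded $t$-structures with $\cA\leq\cH\leq\cA[1]$. The inclusions induce isomorphisms $K_0(\cH(\fT))\cong K_0(\mathcal D)\cong K_0(\cA)$.
\end{Theorem}

Under these isomorphisms the class of $X\in\cH(\fT)$ is $[H^0(X)]-[H^{-1}(X)]$.

\subsection{$g$-vectors and canonical decompositions}

Throughout the paper, an algebra is a basic finite dimensional algebra over an algebraically closed field $K$. Let $A$ be an algebra with indecomposable projective modules $P_1,\dots,P_n$. Then $\modd A$ is a length category of rank $n$. We identify a projective module $P$ with the weight $[P]=\dim\Hom_A(P,-)$, so that $[P_k]=\be_k$. The $g$-vectors of $\tau$-tilting theory \cite{AIR} are then integral weights.

\begin{Theorem}\label{thmchambers}
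(i) \cite{AIR,C} For each basic support $\tau$-tilting pair, the $g$-vectors of its indecomposable summands form a $\ZZ$-basis of $\ZZ^n$. These bases form a $\mathcal G$-system $\mathcal G(A)$.

(ii) \cite{BST,A1} The TF equivalence classes with nonempty interior are exactly the cones $\cone^\circ(G)$ with $G\in\mathcal G(A)$.
\end{Theorem}

Write an integral weight as $\theta=[P^0]-[P^1]$, where $P^0$ and $P^1$ have no common summand, and put $\Hom(\theta)=\Hom_A(P^1,P^0)$. We regard $f\in\Hom(\theta)$ as a two-term complex. For $f\in\Hom(\theta)$ and $g\in\Hom(\eta)$, let $E(f,g)$ be the dimension of $\Hom(f,g[1])$ in the homotopy category. It vanishes if and only if the map
$$\Hom_A(f,\Coker g):\Hom_A(P^0,\Coker g)\to\Hom_A(P^1,\Coker g)$$
is surjective. Let $E(\theta,\eta)$ be the minimum of $E(f,g)$. It is attained on a dense open subset of $\Hom(\theta)\times\Hom(\eta)$. Taking direct sums shows that $E(a\theta,b\eta)\leq ab\,E(\theta,\eta)$ for positive integers $a,b$.

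We write $\theta=\theta_1\oplus\dots\oplus\theta_r$ if a general element of $\Hom(\theta)$ is isomorphic to a direct sum of elements of $\Hom(\theta_1),\dots,\Hom(\theta_r)$. We call $\theta$ {\bf indecomposable} if a general element of $\Hom(\theta)$ is indecomposable.

\begin{Theorem}\cite{DF}\label{thmdf}
Every integral weight is a direct sum of indecomposable ones, uniquely up to order. We have $\theta_1+\dots+\theta_r=\theta_1\oplus\dots\oplus\theta_r$ if and only if $E(\theta_i,\theta_j)=0$ for all $i\neq j$. In this case the indecomposable summands of the sum are those of $\theta_1,\dots,\theta_r$.
\end{Theorem}

This is the {\bf canonical decomposition}. Let $\ind\theta$ be the set of indecomposable summands of $\theta$, and let $\ind\mathbb N\theta=\bigcup_{\ell\geq1}\ind(\ell\theta)$.

\begin{Theorem}\label{thmai}
Let $\theta$ be an integral weight.

(i) \cite{AI} We have $\cone^\circ(\ind\theta)\subseteq[\theta]$. In particular, $\ind\mathbb N\theta$ lies in the closure of $[\theta]$.

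(ii) \cite{AI,F} If $M\in\oT_\theta$, then $\Hom_A(g,M)$ is surjective for some $\ell\geq1$ and some $g\in\Hom(\ell\theta)$.
\end{Theorem}

\begin{Conjecture}\cite[Conjecture 1.2]{AI}\label{conjai}
For every integral weight $\theta$, we have $[\theta]=\cone^\circ(\ind\mathbb N\theta)$.
\end{Conjecture}

\section{Additive functions on abelian categories}

In this section $\cH$ is an essentially small abelian category such that $K_0(\cH)$ is finitely generated. We assume no chain condition on $\cH$. Let $C(\cH)$ be the set of homomorphisms $K_0(\cH)\to\RR$ which are nonnegative on all objects. Equivalently, these are the functions from objects to $\RR_{\geq0}$ which are additive on short exact sequences. We write $\alpha\leq\beta$ if $\beta-\alpha\in C(\cH)$.

\subsection{Real valued additive functions}

For $\alpha,\beta\in C(\cH)$ and $X\in\cH$, put
$$(\alpha\wedge\beta)(X)=\inf\sum_{i=1}^r\min\{\alpha(X_i/X_{i-1}),\,\beta(X_i/X_{i-1})\}.$$
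The infimum is taken over all finite filtrations $0=X_0\subseteq\dots\subseteq X_r=X$.

\begin{Lemma}\label{lemwedge}
The function $\alpha\wedge\beta$ lies in $C(\cH)$, and it is bounded above by both $\alpha$ and $\beta$.
\end{Lemma}

\begin{proof}
The function is nonnegative, and the trivial filtration gives the upper bounds. Let $0\to X\to Y\to Z\to0$ be exact. A filtration of $X$ followed by the preimage of a filtration of $Z$ is a filtration of $Y$. Hence
$$(\alpha\wedge\beta)(Y)\leq(\alpha\wedge\beta)(X)+(\alpha\wedge\beta)(Z).$$
Conversely, let $(Y_i)$ be a filtration of $Y$. Put $X_i=X\cap Y_i$, and let $Z_i$ be the image of $Y_i$ in $Z$. We have exact sequences
$$0\to X_i/X_{i-1}\to Y_i/Y_{i-1}\to Z_i/Z_{i-1}\to0.$$
Since $\min\{a+a',b+b'\}\geq\min\{a,b\}+\min\{a',b'\}$, the sum for $(Y_i)$ is at least the sum for $(X_i)$ plus the sum for $(Z_i)$. This gives the opposite inequality.
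\end{proof}

\begin{Lemma}\label{lemriesz}
Let $\gamma,\alpha_1,\dots,\alpha_r\in C(\cH)$ with $\gamma\leq\alpha_1+\dots+\alpha_r$. Then $\gamma=\gamma_1+\dots+\gamma_r$ for some $\gamma_j\in C(\cH)$ with $\gamma_j\leq\alpha_j$.
\end{Lemma}

\begin{proof}
By induction it suffices to treat $r=2$. Put $\gamma_1=\alpha_1\wedge\gamma$ and $\gamma_2=\gamma-\gamma_1$. By Lemma \ref{lemwedge}, both lie in $C(\cH)$ and $\gamma_1\leq\alpha_1$. Every object $Y$ satisfies
$$\gamma(Y)-\alpha_2(Y)\leq\min\{\alpha_1(Y),\gamma(Y)\}.$$
Sum this over the factors of a filtration of $X$ and take the infimum. We get $\gamma(X)-\alpha_2(X)\leq\gamma_1(X)$, which means $\gamma_2\leq\alpha_2$.
\end{proof}

\begin{Theorem}\label{thmsimplicial}
The cone $C(\cH)$ is simplicial.
\end{Theorem}

\begin{proof}
It is a closed convex cone in a finite dimensional space. It contains no line, because the classes of objects generate $K_0(\cH)$. So it is spanned by its extremal rays, and it suffices to show that vectors on distinct extremal rays are linearly independent.

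Since the cone contains no line, a nontrivial relation has the form $\sum_{i\in I}\alpha_i=\sum_{j\in I'}\alpha_j$. Here $I$ and $I'$ are disjoint nonempty finite sets, and the $\alpha$'s are nonzero vectors on pairwise distinct extremal rays. Fix $i\in I$. Then $\alpha_i\leq\sum_{j\in I'}\alpha_j$. By Lemma \ref{lemriesz}, we have $\alpha_i=\sum_{j\in I'}\gamma_j$ with $0\leq\gamma_j\leq\alpha_j$. By extremality, $\gamma_j$ lies on the ray of $\alpha_i$ and on the ray of $\alpha_j$. Hence every $\gamma_j$ is zero, which is absurd.
\end{proof}

\subsection{Integer valued additive functions}

\begin{Theorem}\label{thminteger}
Let $\theta\in C(\cH)$ take integer values, and let $\cS=\{X\in\cH\mid\theta(X)=0\}$.

(i) $\cS$ is a Serre subcategory. All objects of $\cH/\cS$ have finite length, and $\cH/\cS$ has only finitely many simple objects $Q_1,\dots,Q_s$.

(ii) Let $\bp_i(X)$ be the multiplicity of $Q_i$ in the image of $X$ in $\cH/\cS$. Then the sequence
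$$K_0(\cS)\longrightarrow K_0(\cH)\xrightarrow{(\bp_1,\dots,\bp_s)}\ZZ^s\longrightarrow0$$
is exact.

(iii) The elements of $C(\cH)$ which vanish on $\cS$ form the cone $\cone(\bp_1,\dots,\bp_s)$. Such an element $\eta$ equals $\sum_i\eta(Q_i)\bp_i$.
\end{Theorem}

\begin{proof}
Since $\theta$ is additive and nonnegative, $\cS$ is a Serre subcategory. We use the localization sequence \cite{H}
$$K_0(\cS)\to K_0(\cH)\to K_0(\cH/\cS)\to0.$$
It shows that every homomorphism $K_0(\cH)\to\RR$ which vanishes on $\cS$ descends to $\cH/\cS$. In particular $\theta$ descends, and its value on a nonzero object of $\cH/\cS$ is a positive integer. So an object $X$ of $\cH/\cS$ has length at most $\theta(X)$.

By the Jordan--H\"older theorem, $K_0(\cH/\cS)$ is free on the classes of the simple objects. It is finitely generated, being a quotient of $K_0(\cH)$. This proves (i) and (ii). An additive function on $\cH/\cS$ is determined by its values on $Q_1,\dots,Q_s$, and it is nonnegative if and only if these values are. This proves (iii).
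\end{proof}

\section{The heart fan of a length category}

In this section $\cA$ is a length category of rank $n$.

\subsection{Cones of torsion classes}

For a torsion pair $(\fT,\fF)$ in $\cA$, put
$$C(\fT)=\{\theta\in\RR^n\mid\theta\geq0\text{ on }\fT\text{ and }\theta\leq0\text{ on }\fF\}.$$
The class $\fT$ is closed under quotients and $\fF$ is closed under subobjects. So $\theta\in C(\fT)$ if and only if $\fT\subseteq\oT_\theta$ and $\fF\subseteq\oF_\theta$. In other words,
\begin{equation}\label{eqninterval}
\theta\in C(\fT)\quad\Longleftrightarrow\quad\fT_\theta\subseteq\fT\subseteq\oT_\theta.
\end{equation}
By Theorem \ref{thmhrs}, the weights of $\cA$ are exactly the real valued additive functions on $\cH(\fT)$, and $C(\fT)=C(\cH(\fT))$.

\begin{Definition}
The {\bf heart fan} $\Sigma(\cA)$ is the set of all faces of the cones $C(\fT)$, where $\fT$ runs through the torsion classes of $\cA$.
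\end{Definition}

The construction, and the fact that these cones fit together and cover $\RR^n$, are due to \cite{BPPW}. We include the short argument.

\begin{Lemma}\label{lemmeet}
For torsion pairs $(\fT,\fF)$ and $(\fT',\fF')$, we have
$$C(\fT)\cap C(\fT')=\{\theta\in C(\fT)\mid\theta\text{ vanishes on }\fT\cap\fF'\text{ and on }\fF\cap\fT'\}.$$
In particular, this intersection is a face of $C(\fT)$.
\end{Lemma}

\begin{proof}
The inclusion $\subseteq$ is clear. Let $\theta$ lie in the right hand side, and let $t$ be the torsion functor of $\fT$. If $M\in\fT'$, then $M/tM\in\fF\cap\fT'$, so $\theta(M)=\theta(tM)\geq0$. If $M\in\fF'$, then $tM\in\fT\cap\fF'$, so $\theta(M)=\theta(M/tM)\leq0$. Hence $\theta\in C(\fT')$. Each vanishing condition cuts out a face of $C(\fT)$, and an intersection of faces is a face.
\end{proof}

\begin{Theorem}\label{thmfan}
The set $\Sigma(\cA)$ is a complete fan of simplicial cones. It contains $\cone(\be_1,\dots,\be_n)$, and each of its cones lies in a closed orthant.
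\end{Theorem}

\begin{proof}
Each $C(\fT)=C(\cH(\fT))$ is simplicial by Theorem \ref{thmsimplicial}. By Lemma \ref{lemmeet}, any two of these cones meet in a common face, and so the same holds for their faces. By \eqref{eqninterval}, we have $\theta\in C(\oT_\theta)$ for every $\theta$. For $\fT=\cA$, the cone $C(\fT)$ is the positive orthant. Finally, each simple object lies in $\fT$ or in $\fF$, so each coordinate has a constant weak sign on $C(\fT)$.
\end{proof}

We write $\sigma_\theta$ for the unique cone of $\Sigma(\cA)$ which contains $\theta$ in its relative interior.

\begin{Proposition-Definition}\label{prodefcompatible}
For weights $\theta$ and $\eta$, the following are equivalent.

(a) Some cone of $\Sigma(\cA)$ contains both $\theta$ and $\eta$.

(b) $\fT_\theta\cap\fF_\eta=0$ and $\fT_\eta\cap\fF_\theta=0$.

(c) For each $M\in\cA$, the function $f_M(\zeta)=\max_{L\subseteq M}\zeta(L)$ satisfies $f_M(\theta+\eta)=f_M(\theta)+f_M(\eta)$.

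Such weights are called {\bf compatible}. Any set of pairwise compatible weights lies in one cone of $\Sigma(\cA)$.
\end{Proposition-Definition}

\begin{proof}
(a) $\Rightarrow$ (c). Let $\zeta\in C(\fT)$ and $L\subseteq M$. Then $L/(L\cap tM)\in\fF$ and $tM/(L\cap tM)\in\fT$, so $\zeta(L)\leq\zeta(L\cap tM)\leq\zeta(tM)$. Hence $f_M(\zeta)=\zeta(tM)$, which is linear on $C(\fT)$.

(c) $\Rightarrow$ (b). Suppose that $0\neq M\in\fT_\theta\cap\fF_\eta$. Then $f_M(\theta)$ is attained only at $L=M$, and $f_M(\eta)$ only at $L=0$. So $f_M(\theta+\eta)<f_M(\theta)+f_M(\eta)$. The other intersection is treated in the same way.

(b) $\Rightarrow$ (a). We prove the last assertion at the same time. Let $X$ be a set of weights, any two of which satisfy (b). Condition (b) says that $\fT_\theta\subseteq\oT_\eta$ and $\fT_\eta\subseteq\oT_\theta$. So the torsion class $\fT=\bigcap_{\eta\in X}\oT_\eta$ satisfies $\fT_\theta\subseteq\fT\subseteq\oT_\theta$ for all $\theta\in X$. By \eqref{eqninterval}, we get $X\subseteq C(\fT)$.
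\end{proof}

\subsection{TF equivalence classes}

For a weight $\theta$, put
$$D(\theta)=C(\oT_\theta)\cap C(\fT_\theta)=\{\eta\mid\oT_\theta\subseteq\oT_\eta\text{ and }\oF_\theta\subseteq\oF_\eta\}.$$
By Lemma \ref{lemmeet}, this is a cone of $\Sigma(\cA)$, and
\begin{equation}\label{eqnD}
D(\theta)=\{\eta\in C(\oT_\theta)\mid\eta\text{ vanishes on }\cW_\theta\}.
\end{equation}

\begin{Proposition}\label{proclosure}
For every weight $\theta$, the class $[\theta]$ lies in $D(\theta)$ and contains the relative interior of $D(\theta)$. In particular, the closure of every TF equivalence class is a simplicial cone.
\end{Proposition}

\begin{proof}
The first inclusion holds by definition. Let $\eta\in D(\theta)$, let $\varepsilon>0$ and put $\zeta=\eta+\varepsilon\theta$. Then $\oT_\theta\subseteq\oT_\zeta$. Since $\fF_\theta\subseteq\oF_\eta$, we also have $\fF_\theta\subseteq\fF_\zeta$. Two torsion pairs with these inclusions coincide, so $\oT_\zeta=\oT_\theta$. Dually $\oF_\zeta=\oF_\theta$, and hence $\zeta\in[\theta]$. Every point in the relative interior of $D(\theta)$ is of the form $\eta+\varepsilon\theta$, because $\theta\in D(\theta)$. The last assertion follows from Theorem \ref{thmfan}.
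\end{proof}

\begin{Theorem}\label{thmlattice}
Let $\theta$ be an integral weight. There are integral weights $\bp_1,\dots,\bp_s$, which are part of a $\ZZ$-basis of $\ZZ^n$, with the following properties.

(i) $\sigma_\theta=D(\theta)=\cone(\bp_1,\dots,\bp_s)$ and $[\theta]=\cone^\circ(\bp_1,\dots,\bp_s)$.

(ii) $\theta=m_1\bp_1+\dots+m_s\bp_s$ for positive integers $m_1,\dots,m_s$.

(iii) The classes of the $\theta$-stable objects generate the group
$$\{d\in K_0(\cA)\mid\bp_1(d)=\dots=\bp_s(d)=0\}.$$
\end{Theorem}

\begin{proof}
Put $\cH=\cH(\oT_\theta)$, so that $\theta\in C(\cH)$. For $X\in\cH$, we have
$$\theta(X)=\theta(H^0(X))-\theta(H^{-1}(X)).$$
The first term is nonnegative. We also have $-\theta(H^{-1}(X))>0$ unless $H^{-1}(X)=0$. So $\theta(X)=0$ if and only if $X$ is an object of $\oT_\theta$ of weight zero, that is,
\begin{equation}\label{eqnnull}
\{X\in\cH\mid\theta(X)=0\}=\cW_\theta.
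\end{equation}
This computation does not use that $\theta$ is integral.

Apply Theorem \ref{thminteger} to $\cH$ and $\theta$. We obtain the simple objects $Q_1,\dots,Q_s$ of $\cH/\cW_\theta$ and their multiplicity functions $\bp_1,\dots,\bp_s$. These are integral weights, because $K_0(\cH)=K_0(\cA)$. The surjection $K_0(\cA)\to\ZZ^s$ splits, so they are part of a $\ZZ$-basis. Its kernel is generated by the classes of the semistable objects, hence by those of the stable objects. This proves (iii).

By \eqref{eqnD} and Theorem \ref{thminteger} (iii), we have $D(\theta)=\cone(\bp_1,\dots,\bp_s)$ and $\theta=\sum_i\theta(Q_i)\bp_i$. This proves (ii), and it shows that $\sigma_\theta=D(\theta)$.

By Proposition \ref{proclosure}, it remains to show that every $\eta\in[\theta]$ lies in the relative interior of $D(\theta)$. We have $\cH(\oT_\eta)=\cH$ and $\cW_\eta=\cW_\theta$. By \eqref{eqnnull} for $\eta$, the weight $\eta$ is positive on every object of $\cH$ outside $\cW_\theta$. So $\eta(Q_i)>0$ for all $i$.
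\end{proof}

\begin{Corollary}\label{cordimension}
Let $\theta$ be any weight, and let $W_\theta$ be the subgroup of $K_0(\cA)$ generated by the classes of the $\theta$-stable objects. Then
$$\dim[\theta]+\rank W_\theta\leq n.$$
Equality holds if and only if $[\theta]$ contains an integral weight.
\end{Corollary}

\begin{proof}
The class $[\theta]$ annihilates $W_\theta$, which gives the inequality. If it contains an integral weight, then equality holds by Theorem \ref{thmlattice}. Conversely, if equality holds, then $D(\theta)$ spans a rational subspace. So its relative interior contains an integral weight, which lies in $[\theta]$ by Proposition \ref{proclosure}.
\end{proof}

\subsection{Decomposition into primes}

We call a cone of $\Sigma(\cA)$ {\bf rational} if its relative interior contains an integral weight. By Theorem \ref{thmlattice}, every rational cone is unimodular.

\begin{Definition}
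A {\bf prime} of $\cA$ is a primitive vector of $\ZZ^n$ which spans a ray of $\Sigma(\cA)$.
\end{Definition}

\begin{Theorem}\label{thmprime}
(i) Every set of pairwise compatible primes is part of a $\ZZ$-basis of $\ZZ^n$.

(ii) Every $\theta\in\ZZ^n$ has a unique expression $\theta=m_1\bp_1+\dots+m_s\bp_s$, where $\bp_1,\dots,\bp_s$ are distinct pairwise compatible primes and $m_1,\dots,m_s$ are positive integers.

(iii) A nonzero integral weight is a prime if and only if it is not a sum of two nonzero compatible integral weights.

(iv) Every $\theta\in\RR^n$ is uniquely a sum of pairwise compatible nonzero weights which lie on distinct rays of $\Sigma(\cA)$.
\end{Theorem}

\begin{proof}
Take a set of rays of $\Sigma(\cA)$ whose generators are pairwise compatible. By Proposition-Definition \ref{prodefcompatible}, they lie in one cone of $\Sigma(\cA)$. They are extremal rays of this cone, because $\Sigma(\cA)$ is a fan. The cone is simplicial, so they are linearly independent and span a cone $\sigma$ of $\Sigma(\cA)$. If $\theta$ is a sum of nonzero weights, one on each of these rays, then $\sigma=\sigma_\theta$. This proves the uniqueness in (ii) and (iv). The existence in (iv) is Theorem \ref{thmfan}.

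The weights $\bp_i$ of Theorem \ref{thmlattice} are primitive and span the rays of $\sigma_\theta$, so they are primes. This gives the existence in (ii). Applying Theorem \ref{thmlattice} to the sum of a set of pairwise compatible primes gives (i).

If $\theta$ is a sum of two compatible weights, then both lie in $\sigma_\theta$, since $\sigma_\theta$ is a face of a cone which contains them. For a prime $\theta$, they are therefore nonnegative multiples of $\theta$, and they cannot both be nonzero and integral. The converse in (iii) follows from (ii).
\end{proof}

We call the primes in (ii) the {\bf prime summands} of $\theta$.

\begin{Example}
Let $\cA$ be the module category of the Kronecker quiver with three arrows. The cones of its $\mathcal G$-system miss an open cone $U\subseteq\RR^2$. By Theorem \ref{thmchambers} (ii) and Theorem \ref{thmlattice}, no two-dimensional cone of $\Sigma(\cA)$ meets $U$. So every ray in $U$ belongs to $\Sigma(\cA)$, and every primitive integer vector in $U$ is a prime. If $\theta\in U$ has irrational slope, then $\cW_\theta=0$ and the inequality of Corollary \ref{cordimension} is strict.
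\end{Example}

\section{Co-Bongartz completions in the heart fan}

In this section $A$ is an algebra with $n$ simple modules, and $\Sigma(A)=\Sigma(\modd A)$.

\subsection{The $\mathcal G$-system inside the heart fan}

\begin{Proposition}\label{promaximal}
The $n$-dimensional cones of $\Sigma(A)$ are exactly the cones $\cone(G)$ with $G\in\mathcal G(A)$. In particular, the $g$-vector of an indecomposable $\tau$-rigid pair is a prime.
\end{Proposition}

\begin{proof}
An $n$-dimensional cone is rational, so its interior is a TF equivalence class by Theorem \ref{thmlattice}. Conversely, the closure of a TF equivalence class is a cone of $\Sigma(A)$ by Proposition \ref{proclosure}. The first assertion now follows from Theorem \ref{thmchambers} (ii). The second follows because every basic $\tau$-rigid pair is a summand of a support $\tau$-tilting pair \cite{AIR}.
\end{proof}

Thus Theorem \ref{thmprime} extends condition (c) of Definition \ref{defgsystem} to all vectors. We now do the same for condition (b).

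\subsection{Co-Bongartz completions of arbitrary cones}

Fix $J\subseteq\{\be_1,\dots,\be_n\}$, and let $\be_J$ be the sum of its elements. Put $Q=\bigoplus_{\be_k\in J}P_k$. Let $\cA_J=Q^\bot$ be the Serre subcategory of modules which have no composition factor $S_k$ with $\be_k\in J$. Restriction of weights to $\cA_J$ is a surjective linear map $\pi$ with kernel $\RR J$.

If $(\fT,\fF)$ is a torsion pair in $\modd A$, then $(\fT\cap\cA_J,\fF\cap\cA_J)$ is a torsion pair in $\cA_J$. Hence
\begin{equation}\label{eqnprojection}
\pi(C(\fT))\subseteq C(\fT\cap\cA_J).
\end{equation}

\begin{Lemma}\label{lemlift}
The map $\sigma\mapsto\pi(\sigma)$ is an inclusion preserving bijection from the cones of $\Sigma(A)$ which contain $J$ to the cones of $\Sigma(\cA_J)$. Its inverse also preserves inclusions. Moreover, $\dim\sigma=\dim\pi(\sigma)+|J|$, and $\sigma$ is rational if and only if $\pi(\sigma)$ is.
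\end{Lemma}

\begin{proof}
Let $(\fT_0,\fF_0)$ be a torsion pair in $\cA_J$. Then $\fF_0$ is also a torsionfree class in $\modd A$. Every module $M$ has a largest submodule in $\Fac Q$, and the quotient by this submodule lies in $\cA_J$. So the torsion class of $\modd A$ corresponding to $\fF_0$ is $\fT'=\Fac Q\ast\fT_0$. This is the class used in \cite{C} for functorially finite $\fT_0$. We have
$$C(\fT')=\{\theta\mid\pi(\theta)\in C(\fT_0)\text{ and }\theta\geq0\text{ on }\Fac Q\}.$$
In particular $J\subseteq C(\fT')$.

A module $N\in\Fac Q$ is a quotient of a direct sum of $\be_J(N)$ indecomposable summands of $Q$. So $\dim N\leq\be_J(N)\dim A$. Hence, for any weight $\theta$, the weight $\theta+r\be_J$ is nonnegative on $\Fac Q$ when $r$ is large. It follows that $\pi(C(\fT'))=C(\fT_0)$.

The elements of $J$ span rays of $\Sigma(A)$ by Theorem \ref{thmfan}, so they span extremal rays of the simplicial cone $C(\fT')$. The map $\pi$ sends its other generators to linearly independent vectors which span $C(\fT_0)$. So $\pi$ is an isomorphism from the poset of faces of $C(\fT')$ containing $J$ to the poset of faces of $C(\fT_0)$, and it lowers dimensions by $|J|$.

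Conversely, let $(\fT,\fF)$ be a torsion pair in $\modd A$ with $J\subseteq C(\fT)$. Then $\be_J\leq0$ on $\fF$, so $\fF\subseteq\cA_J$. Hence $\fT$ is of the form $\fT'$ considered above. This shows that our map is well defined and surjective.

Suppose that $\sigma$ and $\sigma'$ contain $J$ and that $\pi(\sigma)=\pi(\sigma')$. Choose $\theta$ and $\theta'$ in their relative interiors with $\pi(\theta)=\pi(\theta')$. Then $\theta+\alpha=\theta'+\alpha'$ for some $\alpha,\alpha'\in\cone(J)$. This point lies in the relative interiors of both cones, so $\sigma=\sigma'$. Thus the map is bijective. The inverse preserves inclusions, by the above description of faces.

If $\sigma$ is rational, then so is $\pi(\sigma)$. Conversely, let $\theta$ be an integral weight such that $\pi(\theta)$ lies in the relative interior of $\pi(\sigma)$. Then $\theta+r\be_J$ lies in the relative interior of $\sigma$ for every large integer $r$.
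\end{proof}

\begin{Proposition-Definition}\label{prodefcompletion}
Let $\sigma\in\Sigma(A)$. Among the cones $\sigma'\in\Sigma(A)$ which satisfy
$$J\subseteq\sigma'\quad\text{and}\quad\sigma\subseteq\sigma'+\RR J,$$
there is one which is a face of all the others. We call it the {\bf co-Bongartz completion} of $J$ with respect to $\sigma$, and we denote it by $\mathcal T_J(\sigma)$. It has the following properties.

(i) $\mathcal T_J(\sigma_\theta)=\sigma_{\theta+r\be_J}$ for every weight $\theta$ and all large $r$.

(ii) If $\sigma$ is rational, then $\mathcal T_J(\sigma)$ is unimodular.

(iii) $\mathcal T_J(\cone(G))=\cone(\mathcal T_J(G))$ for $G\in\mathcal G(A)$.
\end{Proposition-Definition}

\begin{proof}
Write $\sigma=\sigma_\theta$, and let $\sigma_0$ be the cone of $\Sigma(\cA_J)$ which contains $\pi(\theta)$ in its relative interior. By \eqref{eqnprojection}, $\pi(\sigma)$ lies in a cone of $\Sigma(\cA_J)$. The point $\pi(\theta)$ is in the relative interior of $\pi(\sigma)$, so $\sigma_0$ is the smallest cone of $\Sigma(\cA_J)$ containing $\pi(\sigma)$.

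The condition $\sigma\subseteq\sigma'+\RR J$ means $\pi(\sigma)\subseteq\pi(\sigma')$. So, by Lemma \ref{lemlift}, the required cone is the unique cone which contains $J$ and is mapped onto $\sigma_0$. For large $r$, it contains $\theta+r\be_J$ in its relative interior. This proves (i), and (ii) follows by Theorem \ref{thmlattice}.

If $\sigma$ has dimension $n$, then so has $\mathcal T_J(\sigma)$. By Proposition \ref{promaximal}, it is then spanned by a basis $G'\in\mathcal G(A)$. This basis satisfies condition (b) of Definition \ref{defgsystem}, which proves (iii).
\end{proof}

\section{Primes and canonical decompositions}

In this section $A$ is an algebra. By Theorem \ref{thmai} (i) and Theorem \ref{thmlattice}, every canonical summand of a multiple of $\theta\in\ZZ^n$ is a nonnegative combination of the prime summands of $\theta$. So the decomposition into primes refines the canonical decomposition. We now examine when the two agree.

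\subsection{Primes which are not wild}

We call a prime $\bp$ {\bf wild} if $E(\ell\bp,\ell\bp)>0$ for all $\ell\geq1$.

\begin{Lemma}\label{lemtame}
Let $\theta$ and $\eta$ be compatible integral weights with $E(\eta,\eta)=0$. Then some $f\in\Hom(\eta)$ satisfies $\Coker f\in\oT_\theta$.
\end{Lemma}

\begin{proof}
Suppose that there is no such $f$. Write $\eta=[P^0]-[P^1]$, and let $c$ be the maximum of $-\theta(X)$ over the quotients $X$ of $P^0$. Fix an integer $r>\max\{c,1\}$. The variety $\Hom(\eta)^r$ is irreducible, so we can choose $f_1,\dots,f_r\in\Hom(\eta)$ with $E(f_i,f_j)=0$ for all $i\neq j$. Put $M_j=\Coker f_j$.

Let $X$ be a quotient of $M_j$ and let $i\neq j$. The map $\Hom_A(f_i,M_j)$ is surjective, hence so is $\Hom_A(f_i,X)$. Therefore
\begin{equation}\label{eqnquotient}
\eta(X)=\dim\Hom_A(M_i,X)\geq0.
\end{equation}
In particular $M_j\in\oT_\eta$.

Since $M_j\notin\oT_\theta$, it has a quotient $Y_j$ with $\theta(Y_j)\leq-1$. Put $Y=Y_1\oplus\dots\oplus Y_r$. Let $u:P^0\to Y$ be the map whose components are the surjections $P^0\to M_j\to Y_j$, and put $Z=\Coker u$. Then $Z\in\oT_\eta$. We claim that $Z\in\fT_\eta$.

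Otherwise, choose a nonzero quotient $S$ of $Z$ with $\eta(S)=0$, of minimal dimension. All proper nonzero quotients of $S$ have positive $\eta$-weight, so all proper nonzero submodules of $S$ have negative $\eta$-weight. The surjection $v:Y\to Z\to S$ is nonzero on some summand $Y_j$. The image $v(Y_j)$ has nonnegative $\eta$-weight by \eqref{eqnquotient}, so it equals $S$. Thus $S$ is a quotient of $M_j$. By \eqref{eqnquotient} again, $\Hom_A(M_i,S)=0$ for all $i\neq j$. So $v$ vanishes on every summand other than $Y_j$. Then $vu$ is the surjection $P^0\to Y_j\to S$, whereas $vu=0$. This proves the claim.

Since $\theta$ and $\eta$ are compatible, we have $\fT_\eta\subseteq\oT_\theta$, and so $\theta(Z)\geq0$. We get
$$-r\geq\theta(Y)=\theta(\im u)+\theta(Z)\geq-c,$$
which contradicts the choice of $r$.
\end{proof}

\begin{Proposition}\label{protame}
Let $\theta$ and $\eta$ be compatible integral weights with $E(\eta,\eta)=0$. Then $E(\ell\theta,\eta)=0=E(\eta,\ell\theta)$ for some $\ell\geq1$.
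\end{Proposition}

\begin{proof}
By Lemma \ref{lemtame} and Theorem \ref{thmai} (ii), we have $E(\ell_1\theta,\eta)=0$ for some $\ell_1\geq1$.

For the other equality we pass to $A^{\rm op}$. Let $D=\Hom_K(-,K)$, and put $\zeta^*=-\zeta\circ D$ for each weight $\zeta$. The duality $D$ sends $\fF_\zeta$ to $\fT_{\zeta^*}$, and it sends $\fT_\zeta$ to $\fF_{\zeta^*}$. So $\theta^*$ and $\eta^*$ are compatible by Proposition-Definition \ref{prodefcompatible}. The duality $\Hom_A(-,A)$ on projective modules gives $E(\zeta_1,\zeta_2)=E(\zeta_2^*,\zeta_1^*)$. The first step, applied to $A^{\rm op}$, now gives $E(\eta,\ell_2\theta)=0$ for some $\ell_2\geq1$. Take $\ell=\ell_1\ell_2$.
\end{proof}

\begin{Theorem}\label{thmonewild}
Let $\theta=m_1\bp_1+\dots+m_s\bp_s$ be the decomposition of an integral weight into primes. Assume that at most one of $\bp_1,\dots,\bp_s$ is wild. Then
$$\ell\theta=\ell m_1\bp_1\oplus\dots\oplus\ell m_s\bp_s$$
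for some $\ell\geq1$, and $[\theta]=\cone^\circ(\ind\mathbb N\theta)$.
\end{Theorem}

\begin{proof}
Let $i\neq j$. One of the two primes, say $\bp_i$, has a positive multiple $\eta$ with $E(\eta,\eta)=0$. By Proposition \ref{protame}, suitable positive multiples of $\bp_i$ and $\bp_j$ have vanishing $E$ in both directions. This persists on passing to further multiples. So Theorem \ref{thmdf} gives the direct sum decomposition for a sufficiently divisible $\ell$.

The closure of the TF equivalence class of $\bp_i$ is the ray through $\bp_i$. By Theorem \ref{thmai} (i), the indecomposable summands of $\ell m_i\bp_i$ lie on this ray. Hence $\ind\mathbb N\theta$ meets every ray of $\sigma_\theta$. It is contained in $\sigma_\theta$, again by Theorem \ref{thmai} (i). So $\cone(\ind\mathbb N\theta)=\sigma_\theta$, and Theorem \ref{thmlattice} completes the proof.
\end{proof}

An $E$-tame algebra has no wild primes. So Theorem \ref{thmonewild} contains the fact, proved in \cite{AI}, that Conjecture \ref{conjai} holds for such algebras.

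\subsection{A counterexample with two wild primes}

Let $H$ be the path algebra of the Kronecker quiver with three arrows. Denote its indecomposable projective modules by $P$ and $P'$, so that $\dim\Hom_H(P',P)=3$. Both have endomorphism algebra $K$. Put $\theta_0=[P]-[P']$.

Let $B$ be any connected algebra with $m$ simple modules $L_1,\dots,L_m$. Let $\varepsilon_1,\dots,\varepsilon_m$ be corresponding primitive orthogonal idempotents, and put $R_i=B\varepsilon_i$. The algebra $A=H\otimes_KB$ has $2m$ simple modules. For $q\in\RR^m$, define the weight
$$\theta_q=\sum_{i=1}^mq_i\big([P\otimes R_i]-[P'\otimes R_i]\big).$$
An $A$-module $N$ is the direct sum of the $H$-modules $\varepsilon_iN$, and
\begin{equation}\label{eqntensor}
\theta_q(N)=\sum_{i=1}^mq_i\,\theta_0(\varepsilon_iN).
\end{equation}

\begin{Theorem}\label{thmcounter}
Let $p\in\ZZ^m_{>0}$ and $\theta=\theta_p$.

(i) $[\theta]=\{\theta_q\mid q\in\RR^m_{>0}\}$. In particular, $[\theta]$ has dimension $m$.

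(ii) For every $\ell\geq1$, the weight $\ell\theta$ is indecomposable. In particular, $\cone(\ind\mathbb N\theta)$ is a ray.

Hence Conjecture \ref{conjai} fails for $A$ whenever $m\geq2$.
\end{Theorem}

\begin{proof}
(i) Let $(\fT,\fF)$ be a torsion pair in $\modd H$. The algebra $B$ acts on an $A$-module $N$ by $H$-linear endomorphisms, and these preserve the torsion submodule. So the $A$-modules whose restrictions to $H$ lie in $\fT$, respectively in $\fF$, form a torsion pair $(\fT^A,\fF^A)$ in $\modd A$.

Let $q\in\RR^m_{>0}$, and take $(\fT,\fF)=(\oT_{\theta_0},\fF_{\theta_0})$. By \eqref{eqntensor}, the weight $\theta_q$ is nonnegative on $\fT^A$ and negative on the nonzero modules of $\fF^A$. So $\fT^A\subseteq\oT_{\theta_q}$ and $\fF^A\subseteq\fF_{\theta_q}$, and therefore $\oT_{\theta_q}=(\oT_{\theta_0})^A$. In the same way $\oF_{\theta_q}=(\oF_{\theta_0})^A$. These classes do not depend on $q$, so $\theta_q\in[\theta]$ for all $q\in\RR^m_{>0}$.

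Let $Y$ be an indecomposable $H$-module of length two. It is $\theta_0$-semistable, so each $Y\otimes L_i$ is $\theta$-semistable. The weights which vanish on these $m$ modules are exactly the $\theta_q$ with $q\in\RR^m$. The cone $\sigma_\theta$ consists of such weights, and it lies in an orthant by Theorem \ref{thmfan}. Hence $\sigma_\theta=\{\theta_q\mid q\in\RR^m_{\geq0}\}$, and (i) follows from Theorem \ref{thmlattice}.

(ii) Since $\ell\theta=\theta_{\ell p}$, we may assume $\ell=1$. By (i) and Theorem \ref{thmai} (i), the canonical decomposition of $\theta$ has the form $\theta_{q^1}\oplus\dots\oplus\theta_{q^r}$ with nonzero $q^a\in\ZZ^m_{\geq0}$.

For $q\in\ZZ^m_{\geq0}$, put $R^q=\bigoplus_iR_i^{q_i}$. Then $\Hom(\theta_q)=\Hom_A(P'\otimes R^q,P\otimes R^q)$. For $f\in\Hom(\theta_q)$ and $g\in\Hom(\theta_{q'})$, the number $E(f,g)$ is the dimension of the cokernel of a linear map
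\begin{multline*}
\Hom_A(P\otimes R^q,P\otimes R^{q'})\oplus\Hom_A(P'\otimes R^q,P'\otimes R^{q'})\\
\longrightarrow\Hom_A(P'\otimes R^q,P\otimes R^{q'}).
\end{multline*}
Put $h=\dim\Hom_B(R^q,R^{q'})$. The source has dimension $2h$ and the target has dimension $3h$. So
$$E(\theta_q,\theta_{q'})\geq\dim\Hom_B(R^q,R^{q'}).$$
By Theorem \ref{thmdf}, we get $\Hom_B(R^{q^a},R^{q^b})=0$ for all $a\neq b$. The direct sum of the modules $R^{q^a}$ is the projective generator $R^p$. Since $B$ is connected, this forces $r=1$.
\end{proof}

\begin{Example}
Let $B$ be the path algebra of the quiver $1\to2$. Then $A$ has four simple modules and global dimension two, and its modules are the morphisms between representations of the Kronecker quiver with three arrows. The weight $\theta_{(1,1)}$ has exactly two prime summands, $\theta_{(1,0)}$ and $\theta_{(0,1)}$. So the assumption of Theorem \ref{thmonewild} cannot be weakened to allow two wild primes.
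\end{Example}

\section{Complete fans from cluster algebras}

\subsection{Quivers with potential}

Fix a skew-symmetric cluster algebra of rank $n$. Its exchange matrices $B_t=(b^t_{ij})$ are indexed by the vertices $t$ of the $n$-regular tree. Choose a non-degenerate potential over $\mathbb C$ on the initial quiver \cite{DWZ1}. By mutation we get a quiver with potential at every vertex $t$.

Let $\cA_t$ be the category of finite dimensional modules over its completed Jacobian algebra. This algebra may be infinite dimensional, but $\cA_t$ is always a length category of rank $n$. We orient the quivers so that the simple objects of $\cA_t$ satisfy $\dim\Ext^1(S_j,S_i)=[b^t_{ij}]_+$, where $[b]_+=\max\{b,0\}$.

The category $\cA_t$ is the heart of a bounded $t$-structure on the finite dimensional derived category $\mathcal D_t$ of the Ginzburg algebra. Let $t'$ be joined to $t$ by an edge with label $k$.

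\begin{Theorem}\cite{KY}, see also \cite[Section 7]{BS}.\label{thmky}
There is a triangle equivalence $\mathcal D_{t'}\to\mathcal D_t$ which sends $\cA_{t'}$ to the heart $\cH({}^\bot S_k)$. The images $S'_1,\dots,S'_n$ of the simple objects satisfy $S'_k=S_k[1]$, and $[S'_j]=[S_j]+[b^t_{kj}]_+[S_k]$ for $j\neq k$.
\end{Theorem}

Define a piecewise linear map $\varphi_k^t:\RR^n\to\RR^n$, $\theta\mapsto\theta'$, by
$$\theta'_k=-\theta_k,\qquad\theta'_j=\theta_j+[b^t_{jk}]_+\theta_k-b^t_{jk}\min\{\theta_k,0\}\quad(j\neq k).$$
It preserves $\ZZ^n$, and its inverse is $\varphi_k^{t'}$. It sends the $g$-vector of a cluster variable with respect to $t$ to its $g$-vector with respect to $t'$. This was conjectured in \cite[Conjecture 7.12]{FZ} and proved in \cite{DWZ2}.

\subsection{Compatibility between the heart fan and mutations}

\begin{Theorem}\label{thmcluster}
The map $\varphi^t_k$ is linear on each cone of $\Sigma(\cA_t)$, and it maps the cones of $\Sigma(\cA_t)$ bijectively onto those of $\Sigma(\cA_{t'})$.
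\end{Theorem}

\begin{proof}
Write $\cA=\cA_t$, and identify $\cA_{t'}$ with $\cA'=\cH({}^\bot S_k)$ by Theorem \ref{thmky}. The object $S_k$ has no self-extensions, so the torsionfree class corresponding to ${}^\bot S_k$ is $\add S_k$. Thus $(\add S'_k,{}^\bot S_k)$ is a torsion pair in $\cA'$, and tilting $\cA'$ at this pair gives $\cA[1]$.

We apply Theorem \ref{thmhrs} to $\cA$ and to $\cA'$. The hearts $\cH$ with $\cA'\leq\cH\leq\cA[1]$ correspond bijectively to the torsion pairs $(\fT,\fF)$ of $\cA$ with $S_k\in\fF$. They also correspond bijectively to the torsion pairs $(\fT',\fF')$ of $\cA'$ with $S'_k\in\fT'$. For corresponding torsion pairs, $C(\fT)$ and $C(\fT')$ are the same cone $C(\cH)$, written in the coordinates $\theta(S_j)$ and $\theta(S'_j)$ respectively.

This cone lies in the half-space $\theta_k\leq0$. On that half-space, $\varphi_k^t$ is the linear map
$$\theta'_k=-\theta_k,\qquad\theta'_j=\theta_j+[b^t_{kj}]_+\theta_k\quad(j\neq k).$$
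By Theorem \ref{thmky}, this is exactly the change of coordinates. So $\varphi^t_k$ maps the cones $C(\fT)$ with $S_k\in\fF$ linearly and bijectively to the cones $C(\fT')$ with $S'_k\in\fT'$.

Now exchange the roles of $t$ and $t'$. This is possible because mutation of quivers with potential is an involution up to right equivalence \cite{DWZ1}. We find that $\varphi_k^{t'}=(\varphi_k^t)^{-1}$ maps the cones $C(\fT')$ with $S'_k\in\fF'$ linearly and bijectively to the cones $C(\fT)$ with $S_k\in\fT$. A simple object is either torsion or torsionfree, so all torsion classes have been covered. Passing to faces finishes the proof.
\end{proof}

\begin{Corollary}\label{corcluster}
For every vertex $t$, the following statements hold.

(i) $\Sigma(\cA_t)$ is a complete simplicial fan whose rational cones are unimodular. It contains the cone spanned by the $g$-vectors of each cluster with respect to $t$.

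(ii) Every vector of $\ZZ^n$ is uniquely a sum of pairwise compatible primes of $\cA_t$, and these decompositions are respected by the maps $\varphi^t_k$.

(iii) The $g$-vector of a cluster variable is a prime. For the $g$-vector of a cluster monomial, the decomposition into primes is the factorization into cluster variables.
\end{Corollary}

\begin{proof}
The first assertion of (i) follows from Theorems \ref{thmfan} and \ref{thmlattice}. The cluster at a vertex $u$ has the $g$-vectors $\be_1,\dots,\be_n$ with respect to $u$, and these span a cone of $\Sigma(\cA_u)$. Apply Theorem \ref{thmcluster} along the path from $u$ to $t$. This gives the second assertion of (i). Statement (ii) follows from Theorems \ref{thmprime} and \ref{thmcluster}, because $\varphi^t_k$ and its inverse preserve $\ZZ^n$. Statement (iii) follows from (i) and the uniqueness in Theorem \ref{thmprime}.
\end{proof}

\begin{Remark}
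The fan in Corollary \ref{corcluster} is defined from a chosen non-degenerate potential. We do not claim that it is independent of this choice.
\end{Remark}

\begin{thebibliography}{BPPW}

\bibitem[AIR]{AIR} T. Adachi, O. Iyama and I. Reiten, {\em $\tau$-tilting theory}, Compos. Math. {\bf 150} (2014), 415--452.

\bibitem[A1]{A1} S. Asai, {\em The wall-chamber structures of the real Grothendieck groups}, Adv. Math. {\bf 381} (2021), 107615.

\bibitem[A2]{A2} S. Asai, {\em Bicompact torsion classes and conjectures on brick infinite algebras}, arXiv:2604.04505.

\bibitem[AI]{AI} S. Asai and O. Iyama, {\em Semistable torsion classes and canonical decompositions in Grothendieck groups}, Proc. Lond. Math. Soc. (3) {\bf 129} (2024).

\bibitem[BKT]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, {\em Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 120} (2014), 113--205.

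\bibitem[BS]{BS} T. Bridgeland and I. Smith, {\em Quadratic differentials as stability conditions}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 121} (2015), 155--278.

\bibitem[Br]{Br} G. Brookfield, {\em Monoids and categories of Noetherian modules}, Ph.D. thesis, University of California, Santa Barbara, 1997.

\bibitem[BPPW]{BPPW} N. Broomhead, D. Pauksztello, D. Ploog and J. Woolf, {\em The heart fan of an abelian category}, arXiv preprint, 2023.

\bibitem[BST]{BST} T. Br\"ustle, D. Smith and H. Treffinger, {\em Wall and chamber structure for finite-dimensional algebras}, Adv. Math. {\bf 354} (2019), 106746.

\bibitem[C]{C} P. Cao, {\em $\mathcal G$-systems}, arXiv preprint, 2019.

\bibitem[CL]{CL} P. Cao and F. Li, {\em The enough $g$-pairs property and denominator vectors of cluster algebras}, arXiv:1803.05281.

\bibitem[CB]{CB} W. Crawley-Boevey, {\em Additive functions on locally finitely presented Grothendieck categories}, Comm. Algebra {\bf 22} (1994), 1629--1639.

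\bibitem[DIJ]{DIJ} L. Demonet, O. Iyama and G. Jasso, {\em $\tau$-tilting finite algebras, bricks, and $g$-vectors}, Int. Math. Res. Not. IMRN (2019), 852--892.

\bibitem[DF]{DF} H. Derksen and J. Fei, {\em General presentations of algebras}, Adv. Math. {\bf 278} (2015), 210--237.

\bibitem[DW]{DW} H. Derksen and J. Weyman, {\em The combinatorics of quiver representations}, Ann. Inst. Fourier {\bf 61} (2011), 1061--1131.

\bibitem[DWZ1]{DWZ1} H. Derksen, J. Weyman and A. Zelevinsky, {\em Quivers with potentials and their representations I: Mutations}, Selecta Math. {\bf 14} (2008), 59--119.

\bibitem[DWZ2]{DWZ2} H. Derksen, J. Weyman and A. Zelevinsky, {\em Quivers with potentials and their representations II: Applications to cluster algebras}, J. Amer. Math. Soc. {\bf 23} (2010), 749--790.

\bibitem[F]{F} J. Fei, {\em Tropical $F$-polynomials \& general presentations}, J. Lond. Math. Soc. (2) {\bf 107} (2023), 2079--2120.

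\bibitem[FZ]{FZ} S. Fomin and A. Zelevinsky, {\em Cluster algebras IV: Coefficients}, Compos. Math. {\bf 143} (2007), 112--164.

\bibitem[HRS]{HRS} D. Happel, I. Reiten and S. Smal\o, {\em Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. {\bf 120} (1996), no. 575.

\bibitem[H]{H} A. Heller, {\em Some exact sequences in algebraic $K$-theory}, Topology {\bf 3} (1965), 389--408.

\bibitem[KY]{KY} B. Keller and D. Yang, {\em Derived equivalences from mutations of quivers with potential}, Adv. Math. {\bf 226} (2011), 2118--2168.

\bibitem[K]{K} A. D. King, {\em Moduli of representations of finite dimensional algebras}, Quart. J. Math. Oxford (2) {\bf 45} (1994), 515--530.

\bibitem[MP]{MP} K. Mousavand and C. Paquette, {\em A proof of the second brick-Brauer--Thrall conjecture for $E$-infinite algebras}, arXiv:2609.31417.

\bibitem[W]{W} J. Woolf, {\em Stability conditions, torsion theories and tilting}, J. Lond. Math. Soc. (2) {\bf 82} (2010), 663--682.

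\end{thebibliography}

\end{document}
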